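\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Remark}[Lemma]{Remark}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\LL{\mathbb L}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cM{\mathcal M}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\Tr{\operatorname{Tr}}
\def\res{\operatorname{res}}
\def\out{\mathrm{out}}
\def\eps{\varepsilon}

\begin{document}

\title{Spectral expansions and slopes on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathfrak p$ be any prime of a totally real field, with residue field of order $q$. We study the operator $U_{\mathfrak p}$ on overconvergent forms of a fixed classical weight on a Shimura curve with good reduction at $\mathfrak p$. We prove that its spectrum is recurrent: eigenvalues of large slope, divided by an explicit quotient of factorials, converge to the roots of quadratic equations determined by the eigenvalues of the same operator.

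It follows that the generalized eigenforms of finite slope span a dense subspace of the $r$-overconvergent forms for $1/(q+1)<r<q/(q+1)$, and that the slopes obey a Weyl law with error $O(\log T)$. This answers the completeness question of Gouv\^ea and Mazur and the counting question of Calegari for all such curves. The prime $\mathfrak p$ may be inert, ramified, or even.
\end{abstract}

\maketitle

\section{Introduction}

Atkin's operator $U_p$ is compact on the Banach space of $r$-overconvergent modular forms of a given weight and level, for $0<r<p/(p+1)$. Every such form therefore has a formal expansion in generalized eigenforms, ordered by slope, that is, by the valuation of the eigenvalue. There is no spectral theorem over a $p$-adic field, so it is not clear that the expansion represents the form. Gouv\^ea and Mazur \cite{GM} asked whether it does, and the expected range of radii is $1/(p+1)<r<p/(p+1)$; see \cite{Loeffler} and \cite[Conjecture 3.8.6]{Calegari}. Comparing $U_p$ with the hyperbolic Laplacian, Calegari \cite{Calegari} also proposed a Weyl law: the number of slopes up to $T$ should be asymptotic to $T/4\pi$ times the area of the modular curve with $\Gamma_0(p)$ added to the level.

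For $p=2$, level $1$, and weight $0$, Buzzard and Calegari \cite{BC} computed all the slopes, and Loeffler \cite{Loeffler} proved convergence for $5/12<r<7/12$. A recent preprint \cite{Div} obtains density theorems on modular curves, with convergence after sufficiently many applications of $U_p$. Precise information on slopes also comes from the ghost conjecture \cite{BP}, in the cases where it is proved \cite{LTXZ,Wang}. All of this work concerns $\mathrm{GL}_2(\Q_p)$.

Both questions make sense for a Shimura curve over a totally real field $F$, at a prime $\mathfrak p$ of good reduction. When $F_{\mathfrak p}\ne\Q_p$, we know of no case in which either has been answered. In this article we answer both, with no condition on $F_{\mathfrak p}$ or on residual Galois representations.

\begin{Theorem}\label{thm:simple}
Let $X$ be a Shimura curve over $F$, attached to a quaternion algebra split at $\mathfrak p$ and to a sufficiently small level prime to $\mathfrak p$. Let $Z$ be its cover of Iwahori level at $\mathfrak p$, let $q$ be the norm of $\mathfrak p$, and let $\cV$ be the automorphic vector bundle of any classical weight.

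For $1/(q+1)<r<q/(q+1)$, the generalized $U_{\mathfrak p}$-eigenforms of finite slope span a dense subspace of the $r$-overconvergent sections of $\cV$. The number of eigenvalues of slope at most $T$, counted with multiplicity, is
$$
 \operatorname{rank}(\cV)\,\frac{\operatorname{area}(Z)}{4\pi}\,T+O(\log T).
$$
\end{Theorem}

Theorem \ref{thm:simple} is a short form of Theorems \ref{thm:expansion} and \ref{thm:weyl}. Both rest on a recurrence property of the spectrum, Theorem \ref{thm:recurrence}, which describes eigenvalues and not only their valuations. As far as we know, it is new for modular curves as well. For instance, in weight $0$ it shows that, in the normalization of Section \ref{sec:statements}, there are eigenvalues
$$
 \frac{2q}{q+1}\,\varpi^{(q-1)M}
 \left(\frac{M!\,((q+1)M)!}{(2M)!\,(qM)!}\right)^2(1+o(1)),
 \qquad M=M_0p^i,\quad i\to\infty,
$$
where $\varpi$ is a uniformizer of $F_{\mathfrak p}$ and $M_0$ is a fixed integer. We review the earlier work in Section \ref{sec:review} and give the full statements in Section \ref{sec:statements}.

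\smallskip
\noindent{\bf Notations.} We write $q=p^d$ and $P=q+1$. On $\C_p$ we normalize $|p|=1/p$ and $v(\varpi)=1$, and slopes are measured by $v$. The symbol $|\cdot|$ is always $p$-adic. For an integer $m$ we put $\langle m\rangle=1+\max(m,-m)$. All radii are rational. For $N\in\Z$ we let $(z)_N$ be the rational function $\Gamma(z+N)/\Gamma(z)$. Finally, for a positive integer $M$ we set
$$
 n=PM,\qquad C_M=\frac{(2M)!\,(qM)!}{M!\,(PM)!},\qquad
 \mu_M=-\frac{2q}{P}\,\varpi^{(q-1)M}C_M^{-2}.
$$
The power of $p$ dividing a nonzero $\binom Nk$ is at most $N$. Hence $|C_M|^{\pm1}\le n^{O(1)}$.

\section{Works of Buzzard--Calegari \cite{BC}, Loeffler \cite{Loeffler}, and others}\label{sec:review}

For $p=2$ and level $1$, the powers of $\Delta(2\tau)/\Delta(\tau)$ give a basis of the overconvergent cusp forms of weight $0$. Buzzard and Calegari factor the matrix of $U_2$ in this basis into a lower triangular, a diagonal, and an upper triangular matrix. The outer factors are congruent to the identity, and the diagonal entries are
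\begin{equation}\label{eq:BC}
 d_j=\frac{2^{4j+1}(3j)!^2\,j!^2}{3\,(2j)!^4}.
\end{equation}
The $j$th slope is therefore $v(d_j)$. Loeffler deduced from the same factorization that the eigenforms are an orthogonal basis for $5/12<r<7/12$, and he conjectured similar factorizations for $p=3$ and $5$. He also pointed out that $U_p$ has a kernel for $r<1/(p+1)$, so the lower limit for $r$ cannot be improved. This method needs a curve of genus zero.

Bergdall and Pollack \cite{BP} proposed an explicit series whose Newton polygon should give the slopes under a regularity hypothesis, and they determined the growth of its slopes. Liu, Truong, Xiao, and Zhao \cite{LTXZ} proved the conjecture for $p\ge11$ and residual representations that are locally reducible and very generic. Non-generic cases are treated by Wang \cite{Wang}. These arguments use the representation theory of $\mathrm{GL}_2(\Q_p)$. The density theorems of \cite{Div} come from estimates for the resolvent of $U_p$, and they include the $5$-adic setting of \cite{GM}.

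We also estimate a resolvent. Our bound is uniform, so no power of $U_{\mathfrak p}$ is lost. It comes from a local fact: where canonical subgroups cease to exist, the map $Z\to X$ is isomorphic to $x\mapsto x^q+x^{-1}$. This rational function is also the first approximation to the period map of Gross and Hopkins \cite{GH}, although we will not need that map. Expansions in powers of $x^q+x^{-1}$ involve binomial coefficients, and we take their limits as the order of the pole tends to infinity and tends to $0$ $p$-adically. Calegari \cite{Calegari} had considered limits of this kind for the $2$-adic eigenforms of level $1$.

\section{Statements of main results}\label{sec:statements}

Fix a quaternion algebra over $F$ that is split at $\mathfrak p$ and at exactly one real place, and a sufficiently small level away from $\mathfrak p$. Let $X$ and $Z$ be the Shimura curves of maximal level and of Iwahori level at $\mathfrak p$. In the case of modular curves we add the cusps. We regard the curves over $\C_p$; they need not be connected. We use only the following three facts. For the first two, see \cite{DR,Buzzard} when $F=\Q$ and \cite{Carayol,Jarvis} otherwise.

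\begin{enumerate}
\item[(G1)] The projection $\pi:Z\to X$ extends to a finite flat map of degree $P$ between proper models over the integers $\mathcal O$ of a finite unramified extension of $F_{\mathfrak p}$. The model of $X$ is smooth. The special fibre of $Z$ consists of two copies of that of $X$, crossing at the supersingular points, and every component contains such a point. The completed local ring at a crossing is $\mathcal O[[u,u']]/(uu'-\varpi)$. The map $\pi$ is an isomorphism on the first copy, $u'=0$, and is purely inseparable of degree $q$ on the second.
\item[(G2)] The Atkin--Lehner automorphism $w$ of the model of $Z$ exchanges the two copies. Its square has finite order and descends to $X$.
\item[(G3)] $\cV$ is a vector bundle on $X$, and $w$ lifts to an operator $w^*$ on sections of $\pi^*\cV$ whose square $\delta$ descends to $\cV$ and has finite order.
\end{enumerate}

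After scaling $w^*$, condition (G3) holds for the automorphic bundle of every classical weight, because $w^2$ is the action of the central element $\varpi$. On a modular curve it holds for $\cV=\omega^k$ for every $k\in\Z$.

Choose a square root of $\delta^{-1}$ that is a polynomial in $\delta$ and equals $1$ on invariants, and put $W=w^*\delta^{-1/2}$. Then $W^2=1$.

Define $\nu:Z\to[0,1]$ to be $v(u)$ on the annuli above the crossings, $0$ above the rest of the first copy, and $1$ above the rest of the second. Then $\nu\circ w=1-\nu$. Let $\cA[r,r']$ be the space of sections of $\pi^*\cV$ on $\nu^{-1}[r,r']$, and put
$$
 \cA[r]=\cA[r,r],\qquad \cM(r)=\cA[0,r].
$$
If $t$ is a parameter of the model of $X$ at a supersingular point, then (G1) gives
\begin{equation}\label{eq:t}
 t=\sum_{i\ge1}a_iu^i+\sum_{i\ge0}b_iu'^i,\qquad
 a_1,b_q\in\mathcal O^\times,\quad \varpi\mid b_i\ \text{ for } i<q .
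\end{equation}
So $v(t)=\nu$ for $\nu<q/P$, and $v(t)=q(1-\nu)$ for $\nu>q/P$. For $0<r<q/P$, the map $\pi$ thus identifies $\nu^{-1}[0,r]$ with the complement in $X$ of the discs $v(t)>r$, and $\cM(r)$ is the usual space of $r$-overconvergent forms. The rest of the preimage of this complement is $\nu^{-1}[1-r/q,1]$.

Let $\Tr$ denote summation over the fibres of $\pi$, followed by pull-back to $Z$. Summing over the $q$ other points of a fibre defines
$$
 U=(\Tr-1)W:\cM(r/q)\to\cM(r).
$$
The operator $U$ is compact on $\cM(r)$, and its generalized eigenspaces for nonzero eigenvalues do not depend on $r$. On each eigenspace of $\delta$ it is a nonzero constant times $U_{\mathfrak p}$. For modular forms of weight $k$ and trivial character, $U=p^{1-k/2}U_p$.

Let $\Xi$ be the set of solutions $\xi$ of the equations
\begin{equation}\label{eq:xi}
 -\frac P2\left(\xi+\frac1\xi\right)=\alpha+\frac q\alpha ,
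\end{equation}
where $\alpha$ runs over the nonzero eigenvalues of $U$. It has finitely many points in every closed annulus centred at $0$.

Lemma \ref{lem:model} provides a positive integer $M_0$ depending only on the curves and on fixed coordinates. We call $M\ge2$ \emph{$\eta$-good} if $M_0\mid M$ and $|M|\log M\le\eta$. A sequence of integers is \emph{admissible} if its terms are $\eta$-good with $\eta\to0$. The sequence $M_0p^i$ is an example.

\begin{Theorem}\label{thm:recurrence}
Let $1/P<r<q/P$. There is a finite set $\Xi'\subset\C_p$ for which the following hold.
\begin{enumerate}
\item[(a)] Let $\Lambda\subset\C_p$ be bounded and at positive distance from $\Xi\cup\Xi'\cup\{0\}$. There are $\eta,C>0$ such that $\xi-U/\mu_M$ has an inverse of norm at most $C$ on $\cM(r)$, for all $\xi\in\Lambda$ and all $\eta$-good $M$.
\item[(b)] For every $\xi\in\Xi$ and every admissible sequence, there are eigenvalues $\alpha_M$ of $U$ with $\alpha_M/\mu_M\to\xi$.
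\end{enumerate}
\end{Theorem}

Thus the nonzero limit points of the spectra of the operators $U/\mu_M$ are the points of $\Xi$ and at most finitely many others.

Let $e_T$ be the spectral projector onto the generalized eigenforms of slope at most $T$.

\begin{Theorem}\label{thm:expansion}
Let $1/P<r'<r<q/P$.
\begin{enumerate}
\item[(a)] There is a constant $C$ such that, for all $f\in\cM(r)$ and all $T\ge2$,
$$
 \|f-e_Tf\|_{\cM(r')}\le \exp(C\log^2T)\,|\varpi|^{(r-r')PT/(q-1)}\,\|f\|_{\cM(r)}.
$$
\item[(b)] There is an increasing sequence $T_j\to\infty$, with $T_{j+1}-T_j=O(\log T_j)$, such that $e_{T_j}f\to f$ in $\cM(r)$ for every $f\in\cM(r)$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thm:weyl}
Let $S$ be the number of supersingular points times the rank of $\cV$. Then
$$
 \operatorname{rank}e_T=\frac{q+1}{q-1}\,S\,T+O(\log T).
$$
\end{Theorem}

\begin{Remark}
The number of supersingular points is $(q-1)\operatorname{area}(X)/4\pi$. For modular curves this is the degree of the Hasse invariant. In the compact case $\pi$ is \'etale, and the formula follows by computing $\chi(\mathcal O_Z)$ on both fibres. So Theorems \ref{thm:expansion} and \ref{thm:weyl} imply Theorem \ref{thm:simple}.
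\end{Remark}

\begin{Remark}
Convergence along all cut-offs is proved on every smaller radius. On the radius $r$ itself we prove it only along the sequence $T_j$. We do not claim that $U$ is semisimple.
\end{Remark}

\section{Proof of Theorem \ref{thm:recurrence}}

Fix $r$ with $1/P<r<q/P$. Trivialize $\cV$ on the supersingular discs $v(t)\ge1/(qP)$. Sections above these discs become tuples of functions, and we carry out local computations one entry at a time. Let $|\cdot|_r$ be the supremum norm on $\cA[r]$, and similarly for other radii. We will use two standard facts.

\begin{enumerate}
\item[(F1)] For $1/(qP)\le r_0<q/P$, the map
$$
 \cM(r_0)\oplus H^0(\{v(t)\ge r_0\},\cV)\to\cA[r_0]
$$
has finite-dimensional kernel and cokernel, namely $H^0(X,\cV)$ and $H^1(X,\cV)$. In particular $\cM(r_0)$ is closed in $\cA[r_0]$, and we take $|\cdot|_{r_0}$ as its norm.
\item[(F2)] For $0<r_1<r_0<q/P$, Tate's acyclicity theorem gives an isomorphism of Banach spaces $\cA[r_1,r_0]/\cM(r_0)\cong\cA[r_1]/\cM(r_1)$.
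\end{enumerate}

\begin{Lemma}\label{lem:model}
\begin{enumerate}
\item[(a)] On each supersingular annulus, there is a coordinate $x$ near the circle $\nu=q/P$, with $v(x)=q/P-\nu$, such that a constant multiple $y$ of $t$ satisfies $y=x^q+x^{-1}$.
\item[(b)] There is an $M_0$ such that, as $M\to0$ $p$-adically through multiples of $M_0$,
\begin{equation}\label{eq:W}
 W(y^{-n}\Phi)=\varpi^{(q-1)M}y^n\bigl(W\Phi+o(|\Phi|_r)\bigr)
\end{equation}
uniformly for $\Phi\in\cA[r]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $u'=c_1x_0$ and $t=c_2y$, where $a_1\varpi/c_1=b_qc_1^q=c_2$. By \eqref{eq:t}, the function $y-x_0^q-x_0^{-1}$ has norm less than $1$ on $|x_0|=1$. At $x=x_0$, the polynomial $x^{q+1}-yx+1$ therefore has norm less than $1$, while its derivative is congruent to the unit $-x_0^{-1}$. Newton's method converges on a thin annulus around this circle. It gives a root $x$ with $|x/x_0-1|<1$, which proves (a).

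The operator $W$ is a linear combination of pull-backs by odd powers $w'$ of $w$. The function $\varpi^{q-1}(y\cdot w'^*y)^P$ has absolute value $1$ on the open annuli $1/P<\nu<q/P$. On each circle $\nu=1-r$ it is therefore a root of unity times a function congruent to $1$. Let $M_0$ be a common multiple of the orders of these roots of unity. The $M$th power of the function then tends to $1$, which proves (b).
\end{proof}

For $s\ge1$ put
$$
 R_s=p^{(p^{-s-1}+\cdots+p^{-s-d})/P},
$$
and define $r_s$ so that the circle $|x|=R_s$ is $\nu=1-r_s$. As $s$ grows, $R_s$ decreases to $1$ and $r_s$ increases to $1/P$. Let
$$
 \Omega_s=\nu^{-1}[qr_s,1-r_s]=\{R_s^{-q}\le|x|\le R_s\}
$$
be the preimage of the disc $|y|\le R_s^q$. Let $\rho>1$ be the smaller of the values of $|y|$ on $\nu=r$ and on $\nu=1-r$. We fix $s$ so large that $r_{s-1}>1/(qP)$, $R_{s-1}^q<\rho$, and Lemma \ref{lem:model}(a) holds on $\Omega_{s-1}$.

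Let $\Phi$ be analytic on $\Omega_s$. Write $\Phi^0$ for its restriction to $|x|<1$, viewed as a Laurent series in $y$. Then $\Phi^\infty=\Tr\Phi-\Phi^0$ is the trace over the $q$ sheets with $|x|>1$. We index all Laurent series in $y$ as $\sum_m A_my^{-m-1}$, so that the terms with $m\ge0$ form the polar part. Define
$$
 \sum_m\psi_m(\Phi)y^{-m-1}=\frac{\Tr\Phi}P-\Phi^0=\frac{\Phi^\infty-q\Phi^0}P,
$$
$$
 \sigma\Phi=\Phi-\frac2P\Tr\Phi,\qquad
 \Phi^\flat=\Phi-\frac1q\Phi^\infty(y)\quad\text{on }|x|=R_s .
$$
Since $\Tr\Phi$ is a power series in $y$, we have $\psi_m=\Phi^\infty_m=-\Phi^0_m$ for $m\ge0$. Both $\psi_m$ and $\flat$ kill power series in $y$. The function $\Phi^\flat$ depends only on the restriction of $\Phi$ to $|x|=R_s$. For $f\in\cM(r)$ we have $(Wf)^\infty=Uf$.

We next express the $\psi_m$ through rational functions. From now on we write
$$
 m=Pa+c,\qquad 0\le c\le q .
$$
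Suppose that $\Phi\,dy=x^{c-Pb}\,dx/x$ with $b\in\Z$. Taking the residue of $\Phi y^m\,dy$ on $|x|<1$ and on $|x|>1$, we find
\begin{equation}\label{eq:binom}
 \psi_m(\Phi)=\frac qP\binom m{a+b}+\frac1P\binom m{qa+c-b},
\end{equation}
while $\psi_m(\Phi)=0$ in the other classes modulo $P$. Here a binomial coefficient with negative lower entry is zero. The right side of \eqref{eq:binom} is the value at $z=a$ of
$$
 \beta_{c,b}(z)=\frac{\Gamma(Pz+c+1)}{\Gamma(z+b+1)\,\Gamma(qz+c-b+1)} .
$$
This is clear for $m\ge0$. For $m<0$, the pole of the numerator cancels against a pole of the denominator, and this produces the factor $q/P$ or $1/P$.

Put $\gamma_c=\beta_{c,0}$ for $c<q$, and $\gamma_q=(z+1)\beta_{q,0}$. Then $\gamma_c$ is nonzero at the integers $a\ge0$ and has simple zeros at the integers $a<0$. Let $g_m\in\Q^\times$ be its leading Taylor coefficient at $a$. For $\Phi$ as above, define
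$$
 \cR_c(\Phi)=\beta_{c,b}/\gamma_c,\qquad \cR_{c'}(\Phi)=0\quad(c'\ne c),
$$
and extend linearly. We have
\begin{equation}\label{eq:ratio}
 \frac{\beta_{c,b}}{\beta_{c,0}}=\frac1{(z+1)_b\,(qz+c+1)_{-b}} .
\end{equation}
So $\cR_c(\Phi)$ is a rational function, bounded at infinity, whose poles in $|z|\le1$ are simple and lie at negative integers.

Let $\|\cdot\|_s$ be the maximum of the Gauss norms of the discs $|z-a|\le p^{-s}$, $a\in\Z$. If the poles of a rational function $\phi$ in $|z|\le1$ are all integers, let $\phi^{\out}$ be $\phi$ minus its principal parts at these poles. The Mittag-Leffler decomposition and the maximum principle give
$$
 \|\phi^{\out}\|_{s+1}\le\|\phi^{\out}\|_s\le\|\phi\|_s .
$$
By construction,
\begin{equation}\label{eq:mellin}
 \cR_c(\Phi)=\sum_{a<0}\frac{\psi_m(\Phi)/g_m}{z-a}+\cR_c(\Phi)^{\out},
\end{equation}
and the right side takes the value $\psi_m(\Phi)/g_m$ at each integer $a\ge0$. We write $\cR=(\cR_c)_c$.

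\begin{Lemma}\label{lem:mellin}
\begin{enumerate}
\item[(a)] We have $|g_m|^{\pm1}\ll\langle m\rangle^{O(1)}$ and
$$
 |\Phi^\flat|_{1-r_s}\ll\|\cR(\Phi)\|_s\ll|\Phi|_{1-r_s},
$$
and likewise with $s+1$ in place of $s$. Hence $\cR$ extends by continuity to all functions on $|x|=R_s$, with values in the completion for $\|\cdot\|_s$. Formula \eqref{eq:mellin} and the statement after it hold for all $\Phi$ analytic on $\Omega_s$.
\item[(b)] Let $\Phi$ be analytic on $R_s\le|x|\le R_{s-1}$, and let $|\chi_m|\ll R_{s-1}^{qm}$ for $m<0$. There is a $\Theta$ analytic on $\Omega_s$ with $\cR(\Theta)^{\out}=\cR(\Phi)^{\out}$ and $\psi_m(\Theta)=\chi_m$ for all $m<0$.
\end{enumerate}
Both parts hold over any complete extension of $\C_p$.
\end{Lemma}

\begin{proof}
On $|z-a|\le p^{-s}$, the Gauss norm of $z+j$ is $\max(p^{-s},|a+j|)$. This is periodic in $j$, with geometric mean $p^{-(p^{-1}+\cdots+p^{-s})}$. The same holds for $qz+j$, with $s+d$ in place of $s$. So \eqref{eq:ratio} has norm $\ll R_s^{-Pb}$. As $dy/dx$ is a unit, this gives the upper bound in (a).

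The reflection formula gives
\begin{equation}\label{eq:reflection}
 \gamma_c(z)\gamma_{q-c}(-1-z)=\omega_c(z)\,
 \frac{\sin\pi z\,\sin\pi(qz+c)}{\pi\sin\pi(Pz+c)},
\end{equation}
where $\omega_0=-1/q$, $\omega_q=1/q$, and $\omega_c=1/(qz+c)$ otherwise. No $\omega_c$ has a pole in $|z|\le1$. The trigonometric factor vanishes at every integer, with derivative $q/P$. The bound for $g_m$ is clear when $m\ge0$, and \eqref{eq:reflection} then gives it for $m<0$.

For the lower bound we use the identity
\begin{equation}\label{eq:parseval}
 \res_{|x|=R_s}(\Phi^\flat\Phi'\,dy)=-\frac Pq\sum_m\psi_m(\Phi)\psi_{-1-m}(\Phi').
\end{equation}
Neither side changes when a power series in $y$ is added to $\Phi$ or $\Phi'$. To prove it we may therefore assume $\Tr\Phi=\Tr\Phi'=0$, so that $\Phi^\infty=-\Phi^0=\sum\psi_my^{-m-1}$. Computed on $|x|<1$, where $y$ reverses orientation, the residue of $\Phi\Phi'\,dy$ is $-\res_y(\Phi^0\Phi'^0dy)$. The residue of $\Phi^\infty\Phi'\,dy$ on $|x|=R_s$ is $\res_y(\Phi^\infty\Phi'^\infty dy)$. These two evaluations give \eqref{eq:parseval}.

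By \eqref{eq:reflection}, the right side of \eqref{eq:parseval} is
$$
 -\sum_c\sum_{a\in\Z}\res_{z=a}\Bigl(\omega_c(z)\,\cR_c(\Phi)(z)\,\cR_{q-c}(\Phi')(-1-z)\Bigr).
$$
This is $\ll\|\cR(\Phi)\|_s\|\cR(\Phi')\|_s\ll\|\cR(\Phi)\|_s|\Phi'|_{1-r_s}$. Taking $\Phi'dy=x^i\,dx/x$ for all $i$ bounds the Laurent coefficients of $\Phi^\flat$, and (a) follows.

For (b), write $\Phi\,dy=G\,dx/x$, and start with the function $\Theta$ that corresponds to the nonnegative powers of $x$ in $G$. By \eqref{eq:binom}, it has $|\psi_m|\ll R_{s-1}^{qm}$ for $m<0$. For $i\ge1$ and $m<0$, the monomial $x^{-i}$ has $\psi_m=\frac qP\binom m{(m+i)/P}$, read as zero unless $P\mid m+i$. Up to the factor $q/P$, this is a unitriangular integer matrix. We can therefore arrange $\psi_m=\chi_m$ for all $m<0$ by adding a series $\sum_{i\ge1}O(R_{s-1}^{-qi})x^{-i}$, which converges on $\Omega_s$.

Negative powers of $x$ contribute only constants to $\cR_c^{\out}$, and contribute nothing when $c=q$. For $c<q$ we correct the constant with the monomial $x^c$, which has $\cR_c=1$ and $\psi_m=0$ for $m<0$.
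\end{proof}

We will multiply $\cR_c$ by
$$
 H(z)=(z+1)_M\,(z+1)_{-M}=\prod_{j=1}^M\frac{z+j}{z+j-M}.
$$
This cancels the poles at $-M,\dots,-1$ and creates poles at $0,\dots,M-1$. Put $C^+=C_M$ and $C^-=2/C_M$. Let $C^\pm\kappa^\pm_m$ be the leading Laurent coefficient of $H/\gamma_c$ at $z=a\pm M$. We use $\kappa^+_m$ for $a\ge-M$ and $\kappa^-_m$ for $a<M$.

\begin{Lemma}\label{lem:kappa}
Along an admissible sequence, $\|H-1\|_{s'}\to0$ for every $s'$, and for fixed $m$
$$
 \kappa_m^+,\ \kappa_m^-\ \longrightarrow\
 \begin{cases}1/g_m,&m\ge0,\\ 1/(2g_m),&m<0.\end{cases}
$$
For every $\eps>0$, the numbers $\kappa_m^\pm$ and their inverses are $\ll_\eps\exp(\eps\langle m\rangle)$, uniformly along the sequence.
\end{Lemma}

\begin{proof}
Each factor of $H$ differs from $1$ by $M/(z+j-M)$, which has norm at most $|M|p^{s'}$. This proves the first claim.

For $N=\pm M$, the function $\gamma_c(z)H(z+N)/\gamma_c(z+N)$ equals
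\begin{equation}\label{eq:E}
 \frac{(z+1)_{2N}\,(qz+c+1)_{qN}}{(z+1)_N\,(Pz+c+1)_{PN}},
\end{equation}
multiplied by $(z+1)/(z+1+N)$ if $c=q$. Its value at $a$ is $C^\pm\kappa_m^\pm g_m$.

Write $L^*=L!$ for $L>0$ and $L^*=(-1)^L/(-L)!$ for $L<0$. If $j$ is an integer with $\langle j\rangle<\langle L\rangle$, then the leading term of $(j+\epsilon)_L/L^*$ as $\epsilon\to0$ is
$$
 \begin{array}{c|cc}
  & j\ge1 & j\le0\\ \hline
 L>0 & 1 & \epsilon/L\\
 L<0 & L/\epsilon & 1
 \end{array}
$$
times a product of factors $(1+L/i)^{\pm1}$ with $i\ne0$ and $\langle i\rangle\le\langle j\rangle$.

Apply this to \eqref{eq:E} when $2P\langle a\rangle\le|M|^{-1}$. All the factors $1+L/i$ are then units, and they tend to $1$ for fixed $a$. If $a\ge0$, the four arguments $j$ are positive, and the table gives $C_M$ for $N=M$ and $2/C_M$ for $N=-M$. If $a<0$ and $m\ne-1$, none is positive, and we get $C_M/2$ and $1/C_M$. If $m=-1$, then $qa+c+1=1$, and the extra factor $(z+1)/(z+1+N)$ restores the same two values. This proves the limits, and also the bound in this range of $a$.

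For every $a$, the leading coefficient of $H=\binom{z+M}M/\binom zM$ at $a\pm M$ is a quotient of boundedly many binomial coefficients and integers, with entries of size $O(M+\langle a\rangle)$. So $\kappa_m^\pm$ and its inverse are $\ll(M+\langle a\rangle)^{O(1)}$. If $2P\langle a\rangle>|M|^{-1}$, admissibility gives $\log M=o(\langle a\rangle)$, and the bound follows.
\end{proof}

Since $\C_p$ is not locally compact, we take limits along a nonprincipal ultrafilter on the index set of the sequence. Bounded sequences in $\C_p$, modulo those tending to $0$ along the ultrafilter, form a complete algebraically closed field $\LL\supset\C_p$. Every bounded sequence of scalars has a limit in $\LL$, namely its class.

Call a bounded sequence in a Banach space $E$ \emph{tight} if, for every $\eps>0$, it stays within $\eps$ of some finite-dimensional subspace. A tight sequence has a limit in $E\widehat\otimes\LL$, whose norm is the limit of the norms. Bounded operators commute with these limits. Compact operators, such as restriction to a strictly smaller radius, turn bounded sequences into tight ones. The nonzero eigenvalues of a compact operator are determined by its Fredholm series \cite{Serre}, so they are the same over $\LL$ as over $\C_p$. We omit $\widehat\otimes\LL$ from the notation.

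For $f\in\cM(r)$, put
$$
 A=J_Mf=-\frac{2q}{PC_M}\,y^{-n}Wf\in\cA[1-r],\qquad
 B=C_M\,y^nUf\in\cA[r].
$$
Up to bounded factors, $J_M$ multiplies all norms by the same number. By \eqref{eq:W},
\begin{equation}\label{eq:J}
 J_M(Uf/\mu_M)=WB+o(|B|_r).
\end{equation}
The next proposition is the main step of the proof.

\begin{Proposition}\label{prop:limit}
Let $M$ run through an admissible sequence, and let $f=f_M\in\cM(r)$ be such that $|A|_{1-r}$ and $|B|_r$ are bounded.
\begin{enumerate}
\item[(a)] For every $\eps>0$ we have $|A_m|,|B_m|\ll_\eps\exp(\eps m)$ for $m\ge0$, uniformly in $M$.
\item[(b)] The coefficientwise limits $A_\infty$ and $B_\infty$ extend analytically to $\Omega_s$, and
$$
 B_\infty=\sigma A_\infty,\qquad A_\infty^\flat\in W\cM(r_s).
$$
\end{enumerate}
\end{Proposition}

\begin{proof}
By hypothesis, $|A_m|,|B_m|\ll\rho^m$ for $m<0$. Write $\psi_m=\psi_m(Wf)$ and $A'_m=C^-\psi_{m-n}$. The definitions give
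\begin{equation}\label{eq:AB}
\begin{gathered}
 B_m=C^+\psi_{m+n}\quad(m\ge-n),\qquad
 A'_m=A_m+\frac{C^-}{PC^+}B_{m-2n},\\
 A_m=\frac{qC^-}{PC^+}B_{m-2n}\quad(m\ge n).
\end{gathered}
\end{equation}
For $m<n$, the difference $A'_m-A_m$ is $\ll n^{O(1)}\rho^{m-2n}$. So it tends to $0$ uniformly, and $|A'_m|\ll\rho^m$ for $m<0$.

Let $\cR_c=\cR_c(Wf)$ and $\cT_c=(H\cR_c)^{\out}$. The partial fraction expansion of $H\cR_c$ is
\begin{equation}\label{eq:pf}
 H\cR_c=\sum_{-M\le a<0}\frac{\kappa^+_mB_m}{z-M-a}
 +\sum_{a<0}\frac{\kappa^-_mA'_m}{z+M-a}+\cT_c .
\end{equation}
Its right side takes the values
\begin{equation}\label{eq:values}
 \kappa^+_mB_m\ \text{ at }z=a+M\ \ (a\ge0),\qquad
 \kappa^-_mA'_m\ \text{ at }z=a-M\ \ (0\le a<M).
\end{equation}
These statements are linear relations among the $\psi_m$ and $\cR_c$. They are immediate for Laurent polynomial differentials, and they hold in general by continuity.

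Put $K=\max(1,|f|_{r_{s+1}})$. Lemmas \ref{lem:mellin} and \ref{lem:kappa} give $\|\cT_c\|_{s+1}\ll K$, and the numerators in \eqref{eq:pf} decay geometrically, uniformly in $M$.

Evaluate \eqref{eq:pf} at a point of \eqref{eq:values}. The denominators are nonzero integers of the form $j$ or $j\pm2M$, where $j\ge1$ is the difference of the two indices $a$. Such a denominator has absolute value $|j|$ if $j<|M|^{-1}$, and at least $1/(2M+j)$ in every case. By admissibility its inverse is $\ll_\eps\exp(\eps j)$. Using Lemma \ref{lem:kappa}, and the last formula of \eqref{eq:AB} for $m\ge n$, we obtain
\begin{equation}\label{eq:subexp}
 |A_m|,\ |B_m|\ll_\eps K\exp(\eps m)\qquad(m\ge0).
\end{equation}

It follows that $B=O(K)$ on every fixed circle with $1<|y|\le\rho$. Therefore $Uf=C_M^{-1}y^{-n}B=o(K)$ there. Lemma \ref{lem:mellin}(a) and \eqref{eq:pf} now give
$$
 |f|_{r_{s+1}}\ll\|\cR\|_{s+1}+o(K)\ll1+\|\cT\|_{s+1}+o(K).
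$$
But $\|\cT\|_{s+1}\le\|\cT\|_s\ll|f|_{r_s}$. Thus
\begin{equation}\label{eq:gain}
 K\ll1+|f|_{r_s}.
\end{equation}

Suppose first that $K$ is bounded. Then (a) is \eqref{eq:subexp}. The sequence $f$ is tight in $\cM(r_s)$, and its limit $f_\infty$ satisfies $Uf_\infty=0$. So $\Phi=Wf_\infty$ satisfies $\Phi^\flat=\Phi$.

The bounds above allow us to pass to the limit term by term in \eqref{eq:pf} and \eqref{eq:values}. The two sums merge, and we get
$$
 \cR_c(\Phi)=\sum_{a<0}\frac{(A_{\infty,m}+B_{\infty,m})/(2g_m)}{z-a}+\cR_c(\Phi)^{\out}.
$$
At $z=a\ge0$, the right side equals both $A_{\infty,m}/g_m$ and $B_{\infty,m}/g_m$. In particular $h=(A_\infty-B_\infty)/2$ is a power series in $y$, convergent for $|y|<\rho$.

Apply Lemma \ref{lem:mellin}(b) with $\chi_m=(A_{\infty,m}+B_{\infty,m})/2$. By \eqref{eq:mellin}, the resulting $\Theta$ has $\cR(\Theta)=\cR(\Phi)$, and $\psi_m(\Theta)=(A_{\infty,m}+B_{\infty,m})/2$ for all $m$. Lemma \ref{lem:mellin}(a) then gives $\Theta^\flat=\Phi^\flat$. Put $\Psi=P^{-1}\Tr\Theta-\Theta$, which is analytic on $\Omega_s$ and has trace zero. We have shown that
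$$
 A_\infty=\Psi+h,\qquad B_\infty=\Psi-h.
$$
Hence $B_\infty=\sigma A_\infty$ and
\begin{equation}\label{eq:flat}
 A_\infty^\flat=-Wf_\infty .
\end{equation}
This proves (b).

Finally, suppose that $K\to\infty$ along a subsequence, and apply the preceding argument to $f/K$. Now $A_\infty=0$, so \eqref{eq:flat} shows that $|f|_{r_s}/K$ has limit $0$. This contradicts \eqref{eq:gain}. So $K$ is always bounded.
\end{proof}

Let $\cD$ be the space of $A\in\cA[1-r,1-r_s]$, over $\LL$, such that $\sigma A$ extends to $\nu^{-1}[r,1-r_s]$ and $A^\flat\in W\cM(r_s)$. The next lemma says that $U/\mu_M$ converges to the operator $W\sigma$ on $\cD$.

\begin{Lemma}\label{lem:tight}
Along an admissible sequence, let $\xi_M$ be bounded and bounded away from $0$, with limit $\xi\in\LL$. Suppose that $A=J_Mf$ is bounded and that $J_M(\xi_Mf-Uf/\mu_M)$ is tight, with limit $\phi$. Then $A$ is tight, its limit lies in $\cD$, and
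\begin{equation}\label{eq:limit}
 \xi A_\infty-W\sigma A_\infty=\phi\qquad\text{on }\nu=1-r .
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{eq:J}, $B$ is bounded and $\xi_MA-WB$ is tight. The polar parts of $A$ and $B$ are tight by Proposition \ref{prop:limit}(a). Denote power series parts by a superscript $+$. Then $\xi_MA^+-(WB^+)^+$ is tight.

Choose $r<r''<q/P$. The sequence $B^+$ is bounded in $\cA[r,r'']$, so $WB^+$ is bounded in $\cA[1-r'',1-r]$. Hence $(WB^+)^+$ is bounded on the discs $v(t)\ge1-r''$, and so it is tight on $\nu=1-r$. It follows in turn that $A^+$, $A$, and $B$ are tight. Proposition \ref{prop:limit}(b) gives the remaining assertions.
\end{proof}

\begin{Lemma}\label{lem:spectrum}
Consider the equation $W\sigma A=\xi A$ on $\nu=1-r$, for $A\in\cD$.
\begin{enumerate}
\item[(a)] There is a finite set $\Xi'\subset\C_p$ such that the only solution is $A=0$ whenever $\xi\in\LL^\times\setminus(\Xi\cup\Xi')$.
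\item[(b)] If $\xi\in\Xi$, there is a nonzero solution that is defined over $\C_p$ and lies in $\cA[r_s,1-r_s]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $g\in\cA[qr_s]$, viewed as a series in $y$, put $Vg=q^{-1}W(g(y))\in\cA[r_s]$, where $g(y)$ is taken on $|x|=R_s$. The same construction maps $\cM(qr_s)$ into $\cM(r_s)$. By (F2), $V$ therefore induces an endomorphism of
$$
 Q=\cA[r_s,qr_s]/\cM(qr_s)\cong\cA[r_s]/\cM(r_s).
$$
By (F1), sections on the discs $v(t)\ge r_s$ map onto a closed subspace of finite codimension in $Q$. Restriction of these sections to $\nu=qr_s$ is compact, so $V$ is compact on $Q$. Hence there are only finitely many $\alpha$ with $|\alpha|\le1$ such that $1/\alpha$ is an eigenvalue of $V$. Let $\Xi'$ consist of $\pm1$ and the solutions of \eqref{eq:xi} for these $\alpha$.

Let $A$ be a solution with $\xi\notin\Xi\cup\Xi'$. The section $\xi^{-1}W\sigma A$ is defined for $r_s\le\nu\le1-r$ and agrees with $A$ on $\nu=1-r$. So $A$ extends to $\cA[r_s,1-r_s]$, and $\sigma A=\xi WA$. Put
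$$
 h=(A-\xi WA)/(1-\xi^2),\qquad\text{so that}\qquad A=h+\xi Wh.
$$
On $\Omega_s$ we have $(1-\xi^2)h=\frac2P\Tr A$. Thus $h$ is a power series in $y$, and
$$
 \Tr Wh=-\tfrac P2(\xi+\xi^{-1})\,h .
$$
Choose a solution $\alpha$ of \eqref{eq:xi} with $|\alpha|\le1$, and put $g=h-\alpha^{-1}Wh$. Then
$$
 (Wg)^\infty=\Tr Wg-Wg=\alpha g,\qquad (Wg)^\flat=\xi^{-1}A^\flat .
$$
Together with $A^\flat\in W\cM(r_s)$, these give $g-\alpha Vg\in\cM(r_s)$.

Since $\xi\notin\Xi'$, the class of $g$ in $Q$ vanishes. So $g\in\cM(qr_s)$ and $Ug=\alpha g$. Since $\xi\notin\Xi$, we get $g=0$, that is, $Wh=\alpha h$. But $\alpha\ne\pm1$, because $\xi\ne\mp1$. Hence $h=0$ and $A=0$, which proves (a).

For (b), let $g\ne0$ satisfy $Ug=\alpha g$ with $\alpha\ne0$. It extends to $\nu<q/P$, and then to $\nu<1-1/(qP)$ by the relation $\alpha g=\Tr Wg-Wg$. Applying $\Tr$ to this relation, we get
$$
 \Tr Wg=\alpha g+Wg,\qquad \Tr g=\frac q\alpha(\alpha g+Wg).
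$$
Also $(Wg)^\flat=W(g-\alpha Vg)$ and $g^\flat=-\alpha^{-1}(Wg)^\flat$. So the span of $g$ and $Wg$ lies in $\cD$ and is stable under $W$ and $\sigma$.

The matrix that these formulas give for $W\sigma$ has determinant $1$ and trace $-\frac2P(\alpha+q/\alpha)$. If the span has dimension $2$, both roots of \eqref{eq:xi} are therefore eigenvalues. If it has dimension $1$, then $W\sigma$ acts by one of the roots. This root is $\pm1$, because $W$ and $\sigma$ are involutions, and so the two roots coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recurrence}]
Since $U$ is compact, for (a) it suffices to bound $\xi-U/\mu_M$ from below. If no such bound holds, there are an admissible sequence, points $\xi_M\in\Lambda$, and forms $f$ with
$$
 |J_Mf|_{1-r}=1,\qquad J_M(\xi_Mf-Uf/\mu_M)\to0 .
$$
Lemma \ref{lem:tight} gives a solution of norm $1$ of \eqref{eq:limit} with $\phi=0$. The limit $\xi$ is not in $\Xi\cup\Xi'\cup\{0\}$, so this contradicts Lemma \ref{lem:spectrum}(a).

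For (b), let $\xi_0\in\Xi$, and let $A_0$ be the solution from Lemma \ref{lem:spectrum}(b). Choose $1/P<r'<r$. The section $y^{-n}WA_0\in\cA[r',r]$ has norm $o(|y^{-n}|_r)$ on $\nu=r'$. By (F2), it is within $o(|y^{-n}|_r)$ of an element of $\cM(r)$. By \eqref{eq:W}, suitable multiples $f_0$ of these elements satisfy $J_Mf_0\to A_0$.

Let $D$ be a closed disc around $\xi_0$ that contains no other point of $\Xi\cup\Xi'\cup\{0\}$. Suppose that, along a subsequence, $U/\mu_M$ has no eigenvalue in $D$. Its resolvent is then analytic on $D$. By (a), it is bounded on the boundary circle of $D$, uniformly for large $M$. By the maximum principle it is uniformly bounded on all of $D$.

For $\xi\in D\setminus\{\xi_0\}$, apply Lemma \ref{lem:tight} to $f=(\xi-U/\mu_M)^{-1}f_0$. We obtain a solution of \eqref{eq:limit} with $\phi=A_0$, whose norm is bounded independently of $\xi$. By Lemma \ref{lem:spectrum}(a), this solution is $A_0/(\xi-\xi_0)$. Letting $\xi\to\xi_0$ gives a contradiction. Hence $D$ contains an eigenvalue of $U/\mu_M$ for all large $M$ in the sequence, and (b) follows by shrinking $D$.
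\end{proof}

\section{Proof of Theorems \ref{thm:expansion} and \ref{thm:weyl}}

Fix $1/P<r'<r<r''<q/P$, and choose a circle $|\xi|=\theta$ that misses $\Xi\cup\Xi'$. Let $E_M$ be the spectral projector for the eigenvalues with $|\alpha|\ge\theta|\mu_M|$. Then
$$
 E_M=e_{T(M)},\qquad T(M)=(q-1)M+O(\log M).
$$

\begin{Lemma}\label{lem:cut}
There are $\eta,C>0$ such that, for all $\eta$-good $M$, the operators $E_M$, $\mu_M^{-1}U(1-E_M)$, and $\mu_MU^{-1}E_M$ have norm at most $C$ on $\cM(r)$, and
\begin{align}
 |f|_{r'}&\le C|\varpi|^{n(r-r')}|f|_r &&\text{for } f\in\ker E_M,\label{eq:high}\\
 |g|_{r''}&\le C|\varpi|^{-n(r''-r)}|g|_r &&\text{for } g\in\operatorname{im}E_M.\label{eq:low}
\end{align}
Moreover, $\operatorname{rank}E_M=nS+O(1)$.
\end{Lemma}

\begin{proof}
Put $U'=U/\mu_M$. By Theorem \ref{thm:recurrence}(a), the resolvent is uniformly bounded on $|\xi|=\theta$. There it has the expansion
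$$
 (\xi-U')^{-1}=\sum_{j\ge0}\xi^{-j-1}U'^j(1-E_M)-\sum_{j\ge0}\xi^jU'^{-j-1}E_M .
$$
Cauchy's inequalities give the three operator bounds.

If \eqref{eq:high} failed for every $\eta$ and $C$, it would fail by an unbounded factor along an admissible sequence. For $f\in\ker E_M$, normalize $|A|_{1-r}=1$. Then $B$ is bounded, by \eqref{eq:J} and the second operator bound. Proposition \ref{prop:limit}(a) shows that $|A|_{1-r'}$ is bounded, and this is \eqref{eq:high}.

Similarly, write $g=Uf$ with $f\in\operatorname{im}E_M$, and normalize $|B|_r=1$. Then $A$ is bounded by the third operator bound. So $|B|_{r''}$ is bounded, and this is \eqref{eq:low}.

Let $V_j$ be the space of meromorphic sections of $\cV$ on $X$ whose only poles are of order at most $j$ at the points $t=0$. By Riemann--Roch, $\dim V_j=jS+O(1)$. For $f\in V_j$, the maximum principle applied to $t^jf$ gives
$$
 |f|_r\le|\varpi|^{-j(r-r')}|f|_{r'}.
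$$
Comparing with \eqref{eq:high}, we see that $V_{n-n_0}\cap\ker E_M=0$ for a constant $n_0$. Hence $\operatorname{rank}E_M\ge nS-O(1)$.

By (F1), there is a fixed subspace of finite codimension in $\cM(r)$ on which $|g|_r$ is bounded by a constant times the norm of the polar part of $g$. Let $g\in\operatorname{im}E_M$ lie in this subspace, and suppose that its coefficients of $t^{-1},\dots,t^{-j}$ vanish. These are $jS+O(1)$ linear conditions, and they imply
$$
 |g|_r\ll|\varpi|^{j(r''-r)}|g|_{r''}.
$$
For $j=n+n_0$ with $n_0$ large, \eqref{eq:low} forces $g=0$. Hence $\operatorname{rank}E_M\le nS+O(1)$.
\end{proof}

For large $Y$, let $p^i$ be the least power of $p$ exceeding $\eta^{-1}\log2Y$. Every multiple of $M_0p^i$ in $[Y,2Y]$ is $\eta$-good, so the gaps between $\eta$-good integers are $O(\log M)$. For every large $T$ we can therefore choose $\eta$-good $M$ and $M'$ with
\begin{equation}\label{eq:bracket}
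 T(M)\le T\le T(M'),\qquad M,M'=\frac T{q-1}+O(\log T).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
The rank of $e_T$ lies between those of $E_M$ and $E_{M'}$. By Lemma \ref{lem:cut} and \eqref{eq:bracket}, both are $PST/(q-1)+O(\log T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
We may assume that $T$ is large. The image of $E_{M'}-E_M$ has dimension $O(\log T)$, and $U$ has norm at most $T^{O(1)}|\varpi|^T$ on it. Take a circle $|\lambda|=\vartheta$, with $\vartheta$ slightly less than $|\varpi|^T$, that separates the slopes at most $T$ from the others. On this circle $|\lambda-\alpha|\ge\vartheta$ for every eigenvalue $\alpha$.

Cramer's rule now bounds $\lambda(\lambda-U)^{-1}$ on the image of $E_{M'}-E_M$ by $T^{O(\log T)}$. Cauchy's inequalities give the same bound for $e_T$ on that image. Since $E_M$ and $E_{M'}$ are uniformly bounded, $e_T$ has norm at most $\exp O(\log^2T)$ on $\cM(r)$. Finally, $f-e_Tf$ lies in $\ker E_M$, so \eqref{eq:high} and \eqref{eq:bracket} give (a).

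For (b), let $T_j$ run through the large values of $T(M)$ for $\eta$-good $M$, in increasing order. The projectors $e_{T_j}$ are uniformly bounded on $\cM(r)$. By (a), applied to the radii $r<r''$, we have $e_{T_j}f\to f$ in $\cM(r)$ for all $f\in\cM(r'')$. Since $\cM(r'')$ is dense in $\cM(r)$, the same holds for every $f\in\cM(r)$.
\end{proof}

\section{Examples}

For the trivial bundle, the constant function has eigenvalue $\alpha=q$, and \eqref{eq:xi} gives $\xi=-1$. Theorem \ref{thm:recurrence}(b) thus provides eigenvalues $-\mu_M(1+o(1))$. These are the eigenvalues displayed in the introduction.

\begin{Example}
Let $F=\Q(\cos\frac{2\pi}7)$ and $\mathfrak p=(2)$, so that $q=8$. Take the trivial bundle on any Shimura curve over $F$ as in Section \ref{sec:statements}, and let $g_1,\dots,g_h$ be the genera of its components. The generalized eigenforms of finite slope span a dense subspace of $\cM(r)$ for $1/9<r<8/9$. The number of slopes up to $T$ is $9\sum_i(g_i-1)T+O(\log T)$. Along $M=M_02^i$ there are eigenvalues
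$$
 \frac{2^{7M+4}}9\left(\frac{M!\,(9M)!}{(2M)!\,(8M)!}\right)^2(1+o(1)).
$$
\end{Example}

\begin{Example}
For modular functions $U=pU_p$, so $U_p$ has eigenvalues asymptotic to
$$
 \frac2{p+1}\,p^{(p-1)M}C_M^{-2}.
$$
This can be compared with Section \ref{sec:review}. For $p=2$ and $M=4j$ it is $\frac13\,2^{4j+1}C_{4j}^{-2}$, while \eqref{eq:BC} reads $d_j=\frac13\,2^{4j+1}C_j^{-2}$. The two have the same valuation, because $v(C_{2j})=v(C_j)$. For $p=3$ and $5$, the constant $2/(p+1)$ is the factor $1/2$, respectively $1/3$, in the diagonal entries conjectured in \cite{Loeffler}.
\end{Example}

\section{Generalizations}

The proofs use only (G1)--(G3), so they apply to any curve with a correspondence of this shape. Here we explain how to remove the assumption that the level is small.

Forms of an arbitrary level prime to $\mathfrak p$ are the invariants of a finite group $G$ acting at a small level. The action commutes with $U$, so Theorem \ref{thm:expansion} holds at every level.

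For the Weyl law, let $\Sigma$ be the divisor of the points $t=0$. In the proof of Lemma \ref{lem:cut}, replace $V_j$ by the space of sections with poles bounded by $\lfloor j/\#G\rfloor\sum_{g\in G}g\Sigma$. All points of this divisor satisfy $v(t)\ge1$, so the argument is unchanged. It shows that $E_M$ embeds $V_{n-n_0}$ in $\operatorname{im}E_M$, equivariantly and with bounded codimension. The dimensions of the invariants therefore differ by $O(1)$, and Riemann--Roch on $X/G$ computes them.

For instance, for every prime $p$, every $N$ prime to $p$, and every even $k$, the number of slopes at most $T$ in weight $k$ and tame level $\Gamma_0(N)$ is
$$
 \frac{[\mathrm{SL}_2(\Z):\Gamma_0(Np)]}{12}\,T+O(\log T).
$$
This error term cannot be improved in general. By \eqref{eq:BC}, for $p=2$, $N=1$, and $k=0$, consecutive cuspidal slopes differ by $2v((3j+1)(3j+2))$, which is $\gg\log j$ for infinitely many $j$.

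\begin{thebibliography}{99}

\bibitem{BP} J. Bergdall and R. Pollack, \emph{Slopes of modular forms and the ghost conjecture}, arXiv:1611.03804; unabridged version, arXiv:1607.04658.

\bibitem{Buzzard} K. Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. \textbf{87} (1997), 591--612.

\bibitem{BC} K. Buzzard and F. Calegari, \emph{Slopes of overconvergent $2$-adic modular forms}, Compos. Math. \textbf{141} (2005), 591--604.

\bibitem{Calegari} F. Calegari, \emph{Congruences between modular forms}, lecture notes, Arizona Winter School, 2013.

\bibitem{Carayol} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. \textbf{59} (1986), 151--230.

\bibitem{DR} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. \textbf{349}, Springer, 1973, 143--316.

\bibitem{Div} \emph{Divisibility of Fourier coefficients and the $U_p$-operator on weakly holomorphic modular forms}, preprint, arXiv:2612.46162.

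\bibitem{GM} F. Q. Gouv\^ea and B. Mazur, \emph{Searching for $p$-adic eigenfunctions}, Math. Res. Lett. \textbf{2} (1995), 515--536.

\bibitem{GH} B. H. Gross and M. J. Hopkins, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. \textbf{158} (1994), 23--88.

\bibitem{Jarvis} F. Jarvis, \emph{Mazur's principle for totally real fields of odd degree}, Compositio Math. \textbf{116} (1999), 39--79.

\bibitem{LTXZ} R. Liu, N. X. Truong, L. Xiao, and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem{Loeffler} D. Loeffler, \emph{Spectral expansions of overconvergent modular functions}, Int. Math. Res. Not. (2007); arXiv:math/0701168.

\bibitem{Serre} J.-P. Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES \textbf{12} (1962), 69--85.

\bibitem{Wang} L. Wang, \emph{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.

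\end{thebibliography}

\end{document}
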